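\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\val}{val}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\title{Optimal hardness of nuclear norm, completion and decomposition for random overcomplete tensors via noise amplification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove, by average-case reductions, lower bounds that match the exponents of the known algorithms for tensors with random asymmetric components. Assume the tensor PCA conjecture, and consider an $(n\times n\times n)$-tensor with $m=n^{3/2+\eps}$ random components and geometrically decaying coefficients. We show that no polynomial time algorithm finds a vector correlated with any component, including the largest one, even if the input has relative error only $2^{-n^{\Omega(\eps)}}$. For equal coefficients and no noise, we show that no efficiently computable relaxation of the nuclear norm is tight at this rank.

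For tensor completion, assuming the noisy XOR conjecture, we prove the analogous statements for $mn^{3/2-\eps}$ observed entries of a tensor with random sign components. Thus the linear dependence of the number of entries on the rank is necessary. The results hold for every order and extend to subexponential time. The main idea is that, for an efficient observer, small components act as Gaussian noise that hides larger ones, and that this effect can be iterated across exponentially separated scales.
\end{abstract}

\section{Introduction}

We study the limits of efficient algorithms for three problems on tensors with random components: decomposition, computing the nuclear norm, and completion. Kivva and Potechin~\cite{KP20} showed that degree-4 sum of squares (SOS) solves all three exactly for an $(n\times n\times n)$-tensor with $m\le n^{3/2}/\polylog(n)$ random asymmetric components and arbitrary coefficients, using $mn^{3/2}\polylog(n)$ entries for completion. Counting parameters would allow about $n^2$ components and about $mn$ entries.

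Assuming that tensor PCA and noisy XOR are hard below their conjectured thresholds, we prove the following.
\begin{itemize}
\item For $m\ge n^{3/2+\eps}$ and a broad class of coefficient sequences, no polynomial time algorithm approximates even the largest component from an input with $n^{\Omega(\eps)}$ correct bits per entry.
\item For $m\ge n^{3/2+\eps}$, equal coefficients and exact input, every polynomial time computable relaxation of the nuclear norm is loose by a polynomial factor.
\item Both statements have analogs for completion from $mn^{3/2-\eps}$ entries.
\item The reductions lose only polynomial factors in time, so they also give the tradeoff between rank and subexponential running time.
\end{itemize}
For order $d$, the exponent $3/2$ becomes $d/2$ throughout.

Our bounds against \emph{arbitrary} algorithms use coefficients of many sizes, the smallest of which are buried in the error of the input. For equal coefficients and negligible error we rule out only convex relaxations; see Question~\ref{q:equal}.

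\subsection{Random Tensors and Hardness Assumptions}

Fix an order $d\ge3$. We scale the components so that their entries have variance one.

\begin{definition}
A \emph{spike} is a tensor $t=u^{(1)}\otimes\dots\otimes u^{(d)}$ with independent random factors. The set of observed entries is $\Omega\subseteq[n]^d$. We use two models.
\begin{itemize}
\item In the \emph{full model}, the factors are uniform on the sphere of radius $\sqrt n$ in $\R^n$. Here $\Omega=[n]^d$ and $N=n^d$.
\item In the \emph{sampled model}, the factors are uniform in $\{\pm1\}^n$. Each index is in $\Omega$ independently with probability $p=N/n^d$, where $n^{d/2}\le N\le n^d/2$.
\end{itemize}
We write $t_1,t_2,\dots$ for independent spikes and $G$ for a tensor of independent $N(0,1)$ entries.
\end{definition}

\begin{definition}
In the full model, let $\mathbb P_\vartheta$ be the law of $\vartheta t+G$. In the sampled model, let $\mathbb P_\vartheta$ be the law of $(\Omega,b)$, where, given $t$ and $\Omega$, the labels $b_\omega\in\{\pm1\}$ for $\omega\in\Omega$ are independent with mean $\vartheta t_\omega$.

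Let $\tau=\tau(n)\ge1$ and $n^{-d}\le\theta_*\le(n^{d/2}/N)^{1/2}$. Hypothesis $\mathsf H(\theta_*,\tau)$ states that no algorithm running in time $\tau n^{O(1)}$ distinguishes $\mathbb P_{\theta_*}$ from $\mathbb P_0$ with error probability $o(1)$ along an infinite sequence of $n$.
\end{definition}

\begin{conjecture}\label{conj}
For every small fixed $\eps>0$, $\mathsf H(\theta_*,1)$ holds with $\theta_*=n^{-\eps}(n^{d/2}/N)^{1/2}$.
\end{conjecture}

In the full model this is the tensor PCA conjecture for the problem introduced in~\cite{RM14}; see~\cite{BB20} for its relation to hypergraph planted clique. In the sampled model it is the partite form of the noisy $d$-XOR conjecture, as formulated for all densities by Bresler and Harbuzova~\cite{BH26}. Only almost perfect detection is assumed to be hard.

\subsection{Previous Work on Tensor Decomposition and Our Contribution}

A line of work~\cite{GM15,MSS16,KP20,DLST22} gives algorithms for random order-3 tensors of rank up to $n^{3/2}/\polylog(n)$. Recently, Jha, Mazzali and Xu~\cite{JMX26} reached rank about $n^{d/2}\ell^{d/2-1}$ in time $n^{\wt O(\ell)}$ for symmetric tensors of order $3$ and $4$. In the other direction, Wein~\cite{Wein23} proved that low-degree polynomials fail beyond rank $n^{d/2}$. Low-degree lower bounds do not imply hardness in general~\cite{Mao26}, and we know of no earlier reduction that answers the following question.

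\begin{enumerate}
\item[(Q1)] \textit{Does overcompleteness beyond $n^{3/2}$ make decomposition hard for all efficient algorithms?}
\end{enumerate}

If noise of size $n^{d/4+\eps}$ is added to each entry of $\sum_i t_i$, then every spike is a tensor PCA instance and hardness is immediate. But this works equally well for rank one, so it says nothing about overcompleteness. We allow noise that is exponentially smaller than the components to be found.

\begin{definition}
Let $I_k=(2^{-k-1},2^{-k}]$. We call $\lambda\in(0,1]^m$ an \emph{$M$-ladder of depth $K$} if each of $I_0,\dots,I_K$ contains at least $M$ of the $\lambda_i$. For such $\lambda$ we put
\[
\T=\sum_{i=1}^m\lambda_it_i,\qquad \wt\T=\T+2^{-K}\sqrt M\,G .
\]
\end{definition}

The basic example is the \emph{geometric ladder} $\lambda_i=2^{-(i-1)/M}$ with $m=(K+1)M$. Its entries $\T_\omega$ have variance $\Theta(M)$, so $\wt\T$ has relative error $\Theta(2^{-K})$.

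\begin{theorem}[Main I]\label{thm:decomp}
Assume Conjecture~\ref{conj} in the full model. Fix $\eps>0$ and let $\lambda$ be any $M$-ladder with $M\ge n^{d/2+\eps}$. If a polynomial time algorithm receives $\wt\T$ and outputs a unit vector $x$, then w.h.p.
\[
|\ip{x}{u_i^{(j)}}|\le n^{-1/4+\eps}\,\|u_i^{(j)}\|\qquad\text{for all }i\in[m],\ j\in[d].
\]
\end{theorem}

Taking $K\approx n^\eps$ in the geometric ladder gives rank about $n^{d/2+2\eps}$ and relative error about $2^{-n^\eps}$. The theorem covers every algorithm that works from arbitrary approximations of the entries to $K-O(\log n)$ bits. For $d=3$ and $m\le n^2/\log^3n$, exhaustive search achieves correlation $\Omega(1/\log n)$; see Appendix~\ref{app}.

\subsection{Tensor Nuclear Norm}

The semidefinite programs of~\cite{PS17,KP20} compute a norm that lies below the nuclear norm and agrees with it on the tensors of interest.

\begin{enumerate}
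\item[(Q2)] \textit{Is some other efficient convex relaxation tight for more components, or from fewer entries?}
\end{enumerate}

\begin{theorem}[Main II]\label{thm:norm}
Assume Conjecture~\ref{conj} in either model and fix $\eps>0$. Let $R$ be a norm on $\R^{n^d}$ with $R(t)\le1$ for every spike. Suppose that
\[
\val(y)=\min\{R(X): X|_\Omega=y\}
\]
can be computed from $(\Omega,y)$ within additive error $1$ in polynomial time. Then w.h.p.
\[
\val\Big(\sum_{i=1}^m t_i|_\Omega\Big)\le n^{\eps}\sqrt{mN/n^{d/2}} .
\]
\end{theorem}

Here the coefficients are equal and there is no noise. The planted decomposition has cost $m$. In the full model the bound is $n^{d/4+\eps}\sqrt m$, which is $o(m)$ once $m\ge n^{d/2+3\eps}$. For $d=3$ and $n\le m\le n^2/\log^3 n$, the nuclear norm in this scaling is $\Omega(m/\log n)$ (Appendix~\ref{app}). So the relaxation of~\cite{KP20} is tight on essentially the largest range available to any efficient norm.

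In the sampled model the bound is $o(m)$ once $N\le mn^{d/2-3\eps}$. Hence, if $R$ assigns value $\Omega(m)$ to the true tensor, minimizing $R$ does not recover it.

\subsection{Tensor Completion}

Barak and Moitra~\cite{BM16} complete a noisy incoherent order-3 tensor approximately from about $mn^{3/2}$ entries. Exact recovery at this sample size is proved in~\cite{PS17} for orthogonal components and in~\cite{KP20} for random ones. The reductions in~\cite{BM16,FR19} explain the factor $n^{3/2}$ for noisy problems, and~\cite{BBTV24} gives lower bounds for noisy tensors of large order. They do not address the dependence on the rank. That question was raised by Jain and Oh~\cite{JO14}, whose experiments suggested $\sqrt m$.

\begin{enumerate}
\item[(Q3)] \textit{Must the number of entries grow linearly with the rank?}
\end{enumerate}

\begin{theorem}[Main III]\label{thm:compl}
Assume Conjecture~\ref{conj} in the sampled model. Fix $\eps>0$ and let $\lambda$ be an $M$-ladder of depth $K\to\infty$ with $M\ge n^\eps N/n^{d/2}$. There is a constant $C_0$ with the following property. If a polynomial time algorithm receives $(\Omega,\wt\T|_\Omega)$ and outputs $\widehat\T$, and $\omega$ is a uniformly random index, then for every fixed $\kappa>0$,
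\[
\Pr\big[\,|\widehat\T_\omega-\T_\omega|\le\kappa\sqrt M\ \big|\ \omega\notin\Omega\,\big]\le C_0\kappa+o(1).
\]
\end{theorem}

For the geometric ladder with $K\approx n^\eps$, this says that $mn^{d/2-2\eps}$ entries with exponentially small error do not let an efficient algorithm reach small constant relative error. Exhaustive search needs only $mn\polylog(n)$ entries.

We prove the three theorems in the following stronger form. They follow from it by applying Conjecture~\ref{conj} with $\eps/4$ and the theorem below with $\eps/2$.

\begin{theorem}[Main IV]\label{thm:general}
Assume $\mathsf H(\theta_*,\tau)$ in place of Conjecture~\ref{conj}. Then Theorems~\ref{thm:decomp},~\ref{thm:norm} and~\ref{thm:compl} hold for running time $\tau n^{O(1)}$, with the condition on $M$ replaced by $M\ge n^\eps\theta_*^{-2}$ and the bound in Theorem~\ref{thm:norm} replaced by $n^\eps\sqrt m/\theta_*$.
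\end{theorem}

For example, let $\ell=n^\gamma$ with $0<\gamma<1$. Suppose that tensor PCA needs more than $e^{\ell}n^{O(1)}$ time at $\theta_*=n^{-d/4-\eps}\ell^{-(d-2)/4}$, that is, that the tradeoff of~\cite{WEM19} is optimal. Then so does decomposition at $M\ge n^{d/2+3\eps}\ell^{d/2-1}$. This is the curve attained in~\cite{JMX26}.

\begin{question}\label{q:equal}
Is decomposition at rank $n^{3/2+\eps}$ hard for arbitrary efficient algorithms when the coefficients are equal and the input is exact?
\end{question}

\subsection{Key ideas of the proofs and difficulties in turning components into noise}

\paragraph{Noise amplification.}
Gaussian noise of size $\sigma$ hides spikes with coefficient up to about $\theta_*\sigma$. A sum of $M$ such spikes has entries of size $\sqrt M\theta_*\sigma$. Suppose we could treat this sum as Gaussian noise. Then, for $M\gg\theta_*^{-2}$, the noise level would grow, and the new noise would hide larger spikes. After $K$ rounds the noise would have grown by a factor of $2^K$, at the cost of only $KM$ components.

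\paragraph{Matching power sums.}
The sum cannot simply be replaced by a Gaussian, because its higher cumulants are detectable. These cumulants depend on the coefficients only through the power sums $\sum_i\lambda_i^{2j}$; compare~\cite{KMW24}. So we take $q$ spikes at a time and move their coefficients slightly, keeping the power sums with $2\le j\le q$ fixed and decreasing $\sum_i\lambda_i^2$. The lost variance goes to the Gaussian noise. Each move converts a constant fraction of the variance of the $q$ spikes.

\paragraph{Making each move invisible.}
There are polynomially many moves, so each must be detectable with advantage at most $n^{-C}$ for a large $C$. The hypothesis only excludes advantage $1-o(1)$. We bridge this gap by showing that the mean of any efficient test agrees with its Taylor polynomial in the signal strength up to $n^{-C}$. Here we adapt an idea of Nagda and Raghavendra~\cite{NR25} for planted clique, which builds on~\cite{HS24}: remove the low-degree part of the test and apply a noise operator. We use reverse hypercontractivity for the final amplification.

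\section*{Notation}

An event holds \emph{with high probability} (w.h.p.) if it has probability $1-n^{-\omega(1)}$. We always assume $m\le n^{O(1)}$. Implied constants may depend on all fixed parameters, but not on $n$.

Algorithms are randomized and may take advice of polynomial length. As usual for Gaussian problems, they use real arithmetic and exact Gaussian samples. Our reductions use advice only to specify coefficients, noise levels and a position in a hybrid argument.

From now on we assume $\mathsf H(\theta_*,\tau)$, fix $\eps>0$, and put
\[
\eta=\eps/5,\qquad \theta=n^{-2\eta}\theta_* .
\]
Note that $M\ge n^\eps\theta_*^{-2}$ implies $M\theta^2\to\infty$. Tensors are restricted to $\Omega$, and $\Omega$ is part of every input. For a vector $\lambda$ we write $p_j(\lambda)=\sum_i\lambda_i^{2j}$.

\section{Preliminaries}

\subsection{Hermite polynomials and hypercontractivity}

Let $\varphi$ be the standard Gaussian density on $\R^D$. For a polynomial $P(\xi)=\sum_\alpha P_\alpha\xi^\alpha$ define
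\[
H_P=\varphi^{-1}P(-\partial)\varphi,\qquad \|P\|^2=\E H_P(G)^2=\sum_\alpha\alpha!\,P_\alpha^2 .
\]
Thus $H_{\xi^\alpha}$ is a product of Hermite polynomials. The following facts are standard; see~\cite{OD14} for background. Part (3) is Gaussian integration by parts.

\begin{fact}\label{fact:hermite}\leavevmode
\begin{enumerate}
\item The density of $a+G$ with respect to $G$ is $\sum_jH_{\ip a\xi^j}/j!$, and $\E\big[H_{\ip a\xi^j}(G)H_{\ip b\xi^j}(G)\big]=j!\ip ab^j$.
\item For $0\le c<1$, the density of $\sqrt{1+c}\,G$ with respect to $G$ is $\sum_kH_{Q_k}$, where $Q_k=(c\|\xi\|^2/2)^k/k!$ and $\|Q_k\|^2=\binom{D/2+k-1}{k}c^{2k}\le(c^2D)^k$.
\item Let $f$ be bounded, let $G_i$ be independent copies of $G$, and let $F(z)=\E f(z+\sum_iG_i)$. Then $\E\big[f(\sum_iG_i)\prod_iH_{P_i}(G_i)\big]=\big(\prod_iP_i\big)(\partial)F(0)$.
\item A polynomial $f$ of degree at most $L$ in independent Gaussians or uniform signs satisfies $\|f\|_4^2\le3^L\|f\|_2^2$.
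\end{enumerate}
\end{fact}

The next theorem is reverse hypercontractivity with exponents $1/2$ and $-1$.

\begin{theorem}[Borell~\cite{Bor82}; Mossel, Oleszkiewicz and Sen~\cite{MOS13}]\label{thm:rhc}
Let $U$ be either the Gaussian operator $Uf(y)=\E f(\frac12y+\frac{\sqrt3}2G)$, or the operator on a finite product probability space that resamples each coordinate independently with probability $3/4$. Then $\E[1/Uf]\le(\E\sqrt f)^{-2}$ for every $f\ge0$.
\end{theorem}

\subsection{Overlaps and even sets}

A \emph{vertex} is a pair consisting of a mode and an index in $[n]$, so each $\omega\in[n]^d$ covers $d$ vertices. A set $S\subseteq[n]^d$ is \emph{even} if it covers every vertex an even number of times. For a sign spike, $\E\prod_{\omega\in S}t_\omega$ is $1$ if $S$ is even and $0$ otherwise. A nonempty even set has even size at least $4$. Let $e_j(\Omega)$ be the number of even subsets of $\Omega$ of size $j$.

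\begin{lemma}\label{lem:overlap}
Fix integers $j,s\ge1$. In the full model, $\E|\ip{t_1}{t_2}|^j=O(n^{dj/2})$. In the sampled model, $\E e_j(\Omega)^s=O(\theta_*^{-2js})$.
\end{lemma}
\begin{proof}
In the full model, $\ip{t_1}{t_2}$ is a product of $d$ independent inner products, each with $j$-th absolute moment $O(n^{j/2})$.

In the sampled model, $\E e_j^s=\sum p^{|S_1\cup\dots\cup S_s|}$, summed over even sets $S_1,\dots,S_s$ of size $j$. Choose the sets one at a time, and suppose the next set has $a\le j$ elements outside the earlier ones. Each new vertex is covered by at least two of these elements, so there are at most $da/2$ new vertices and $O(n^{da/2})$ choices. Their total weight is $O((N/n^{d/2})^a)$. Since $1\le N/n^{d/2}\le\theta_*^{-2}$, this is $O(\theta_*^{-2j})$.
\end{proof}

\subsection{Tests}

\begin{definition}
A \emph{test} is an algorithm $A$ running in time $\tau n^{O(1)}$ whose output is a vector of polynomial dimension with $\sup_y\E\|A(y)\|^2=O(1)$. We write $X\approx_CX'$ if $|\E A(X)-\E A(X')|=O(n^{-C})$ for every real-valued test.
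\end{definition}

The mean output $\bar A(y)=\E A(y)$ is bounded, so total variation distance $O(n^{-C})$ implies $\approx_C$. Adding an independent, efficiently samplable tensor to both sides preserves $\approx_C$.

Our lemmas hold for arbitrary sequences of parameters. Hence a chain of $n^a$ applications of a lemma, each giving $\approx_{C+a}$, gives $\approx_C$: apply the lemma to the worst step for each $n$, and supply this step as advice.

\section{Taylor expansion of efficient tests}

Put $\theta_1=\theta_*/2$ in the full model and $\theta_1=\theta_*/10$ in the sampled model.

\subsection{Amplifying one-sided tests}

\begin{lemma}\label{lem:amp}
Fix $a>0$. No algorithm running in time $\tau n^{O(1)}$ accepts, for infinitely many $n$, with probability at least $n^{-a}$ under $\mathbb P_{\theta_1}$ and at most $n^{-2a-3}$ under $\mathbb P_0$.
\end{lemma}
\begin{proof}
Suppose such an algorithm exists. Given an instance $Y$ from $\mathbb P_{\theta_*}$ or $\mathbb P_0$, run it on $\lceil n^{2a+2}\rceil$ independent randomizations of $Y$, and accept if any run accepts. A randomization has two steps.
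\begin{itemize}
\item In the full model, form $\frac12Y+\frac{\sqrt3}2G'$ with fresh noise $G'$. Then apply an independent Haar orthogonal matrix in each mode.
\item In the sampled model, each index has one of three states: unobserved, $+1$ or $-1$. Replace each state with probability $9/10$ by a fresh sample from its law $\mu_0$ under $\mathbb P_0$. Then multiply the labels by a fresh spike.
\end{itemize}
Randomization preserves $\mathbb P_0$, so under $\mathbb P_0$ we accept with probability $O(1/n)$.

Now let $Y\sim\mathbb P_{\theta_*}$ and condition on its spike $t$. Let $f(y)\in[0,1]$ be the probability of acceptance when the first step outputs $y$. The second step makes the spike uniform, so $\E f\ge n^{-a}$ for every $t$. Let $g(Y)$ be the acceptance probability of one run. We claim that
\begin{equation}\label{eq:inverse}
\E[1/g(Y)]\le(\E\sqrt f)^{-2}\le n^{2a}.
\end{equation}
The second inequality holds because $\sqrt f\ge f$. In the full model the first is Theorem~\ref{thm:rhc}, applied to the function $z\mapsto f(\theta_1t+z)$.

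In the sampled model, let $\mu_\omega$ and $\nu_\omega$ be the laws of the state at $\omega$ before and after the first step. Since $\nu_\omega\le1.1\mu_0$, we have $\frac9{10}\mu_0\ge\frac34\nu_\omega$. So the kernel of the first step at $\omega$ equals $\frac14J_\omega+\frac34\nu_\omega$ for a Markov kernel $J_\omega$, and necessarily $\mu_\omega J_\omega=\nu_\omega$. Therefore $g=JUf$, where $J=\bigotimes_\omega J_\omega$ and $U$ resamples each state from $\nu_\omega$ with probability $3/4$. By Jensen's inequality, $\E_\mu[1/JUf]\le\E_\nu[1/Uf]$. Theorem~\ref{thm:rhc} now gives~\eqref{eq:inverse}.

By Markov's inequality, $g(Y)\ge n^{-2a-1}$ with probability at least $1-1/n$. In that case some run accepts with probability at least $1-e^{-n}$. This contradicts $\mathsf H(\theta_*,\tau)$.
\end{proof}

\subsection{The expansion}

\begin{proposition}\label{prop:taylor}
Fix $C>0$ and an integer $L\ge3(C+1)/\eta$. Let $0\le\vartheta\le n^{-\eta}\theta_*$ and let $A$ be a test.
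\begin{enumerate}
\item In the full model, for every function $\psi$ of the spike with $\|\psi(t)\|\le1$,
\[
\E\ip{A(\vartheta t+G)}{\psi(t)}=\sum_{j\le L}\frac{\vartheta^j}{j!}\,\E\big[\ip{A(G)}{\psi(t)}H_{\ip t\xi^j}(G)\big]+O(n^{-C}).
\]
\item In the sampled model, if $A$ is real-valued,
\[
\E_{\mathbb P_\vartheta}A=\E_{\mathbb P_0}\Big[A\sum_{\substack{S\subseteq\Omega\text{ even}\\ |S|\le L}}\ \prod_{\omega\in S}\vartheta b_\omega\Big]+O(n^{-C}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
In the sampled model put $\psi=1$. Decompose $\bar A=\sum_jA_j$ by degree. In the full model we use the Hermite basis. In the sampled model we use the Fourier basis in the labels, for each fixed $\Omega$. Let $\rho=\vartheta/\theta_1\le10n^{-\eta}$, let $U_\rho\bar A=\sum_j\rho^jA_j$ be the usual noise operator, and define
\[
F=\sum_{j\le L}\rho^jA_j,\qquad B=U_\rho\bar A-F .
\]
Under $\mathbb P_{\theta_1}$, the mean of $\ip{U_\rho\bar A}\psi$ is the left side of the claimed identity, and the mean of $\ip F\psi$ is its main term. So it suffices to show that $\E_{\mathbb P_{\theta_1}}\|B\|\le n^{-C}$ for all large $n$.

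We need three properties of $B$. First, by orthogonality,
\begin{equation}\label{eq:null}
\E_{\mathbb P_0}\|B\|^2=O(\rho^{2L})=O(n^{-2\eta L}).
\end{equation}

Second, $\E_{\mathbb P_{\theta_1}}\|B\|^2=O(1)$. As $U_\rho\bar A$ is bounded, we only need this for $F$. Let $\Lambda$ be the part of degree at most $2L$ of the likelihood ratio $d\mathbb P_{\theta_1}/d\mathbb P_0$, given $\Omega$. In the two models respectively,
\[
\|\Lambda\|_2^2=\sum_{j\le2L}\frac{\theta_1^{2j}}{j!}\E\ip{t_1}{t_2}^j\qquad\text{and}\qquad\|\Lambda\|_2^2=\sum_{j\le2L}\theta_1^{2j}e_j(\Omega).
\]
Hence $\E_\Omega\|\Lambda\|_2=O(1)$ by Lemma~\ref{lem:overlap}. The polynomial $\|F\|^2$ has degree at most $2L$. Applying Fact~\ref{fact:hermite}(4) to the coordinates $F^{(k)}$ of $F$, we get
\[
\E_{\mathbb P_{\theta_1}}\|F\|^2=\E_{\mathbb P_0}\big[\Lambda\|F\|^2\big]\le\E_\Omega\Big[\|\Lambda\|_2\sum_k\|F^{(k)}\|_4^2\Big]=O(1).
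\]

Third, $B(y)$ can be estimated within $n^{-C}/8$, with failure probability $2^{-n}$, in time $\tau n^{O(1)}$. Indeed, $U_\rho\bar A(y)$ and the polynomially many coefficients of $F$ are means of samplable variables with bounded variance, so we can use the median of means. In the full model we do this only when $\|y\|_\infty\le n$, and we reject all other inputs. Those have exponentially small probability under both laws.

Suppose that $\E_{\mathbb P_{\theta_1}}\|B\|>n^{-C}$ for infinitely many $n$. Accept when the estimate of $\|B\|$ is at least $\frac38n^{-C}$. By the Paley--Zygmund inequality and the second property, we accept under $\mathbb P_{\theta_1}$ with probability $\Omega(n^{-2C})$. By~\eqref{eq:null}, we accept under $\mathbb P_0$ with probability $O(n^{2C-2\eta L})=O(n^{-4C-6})$. This contradicts Lemma~\ref{lem:amp} with $a=2C+1$.
\end{proof}

The degree $L$ does not depend on the test. This matters below, where the tests depend on $L$.

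\section{Efficient tests see only the first power sums}\label{sec:step}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:step}
For every $C>0$ there is an integer $q\ge2$ such that the following holds in both models, for every fixed $r$. Let $\sigma'\ge\sigma>0$, and let $\lambda,\lambda'\in\R^r$ have entries in $[0,\theta\sigma/\sqrt{r+1}]$. Suppose that
\[
p_1(\lambda)+\sigma^2=p_1(\lambda')+\sigma'^2\qquad\text{and}\qquad p_j(\lambda)=p_j(\lambda')\quad\text{for }2\le j\le q .
\]
Then $\sum_i\lambda_it_i+\sigma G\approx_C\sum_i\lambda'_it_i+\sigma'G$.
\end{theorem}

Choose $L=2q\ge(3C+3+d)/\eta$. After rescaling we may assume $\sigma^2=r+1$. Then all coefficients are at most $\theta$, and $c=\sigma'^2-\sigma^2$ lies in $[0,r\theta^2]$.

In the sampled model, call $\Omega$ \emph{good} if $e_j(\Omega)\le n^\eta\theta_*^{-2j}$ for all $j\le L$. This can be checked in polynomial time, and by Lemma~\ref{lem:overlap} it holds w.h.p. So in this section we may assume that all tests output $0$ unless $\Omega$ is good. Norm bounds for polynomials are asserted for good $\Omega$.

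\subsection{Symbols of independent sums}

\begin{definition}
Let $\Psi=\sum_j\Psi_j$ be a formal power series in $\xi$, where $\Psi_j$ is homogeneous of degree $j$ and $\Psi_0=1$. Suppose that $\Psi_{\le L}=\sum_{j\le L}\Psi_j$ is efficiently computable and that $\|\Psi_j\|=O(n^{-\eta j})$ for $j\le L$. An efficiently samplable $Z\in\R^\Omega$ has \emph{symbol} $\Psi$ if every real-valued test satisfies
\[
\E A(Z)=\E\big[A(G)H_{\Psi_{\le L}}(G)\big]+O(n^{-C}).
\]
\end{definition}

\begin{lemma}\label{lem:product}
Let $s$ be fixed. Let $Z_1,\dots,Z_s$ be independent given $\Omega$, with symbols $\Psi^{(i)}$. Let $Z'_1,\dots,Z'_s$ be independent given $\Omega$, with symbols $\Psi'^{(i)}$. If $\prod_i\Psi^{(i)}$ and $\prod_i\Psi'^{(i)}$ agree up to degree $L$, then $\sum_iZ_i\approx_C\sum_iZ'_i$.
\end{lemma}
\begin{proof}
Let $A$ be a test and let $w_i=H_{\Psi^{(i)}_{\le L}}(G_i)$. The $w_i$ are independent given $\Omega$ and have bounded second moments. Hence, for each $k$, the map
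\[
y\mapsto A\Big(\sum_{i<k}G_i+y+\sum_{i>k}Z_i\Big)\prod_{i<k}w_i
\]
is a test. Replacing $Z_1,\dots,Z_s$ in turn gives
\[
\E A\Big(\sum_iZ_i\Big)=\E\Big[A\Big(\sum_iG_i\Big)\prod_iw_i\Big]+O(n^{-C}).
\]
Expand $\prod_iw_i$ by degree. A term with degrees $j_1,\dots,j_s$ has $L^2$ norm $O(n^{-\eta\sum_ij_i})$, so the terms of total degree above $L$ contribute $O(n^{-C})$. By Fact~\ref{fact:hermite}(3), the contribution of the other terms depends only on $(\prod_i\Psi^{(i)})_{\le L}$. The same computation applies to the $Z'_i$.
\end{proof}

\subsection{Analysis for the full model}

\begin{proof}[Proof of Theorem~\ref{thm:step} in the full model]
Let $\Phi(\xi)=\E e^{\ip t\xi}$. This series is even, its quadratic part is $\|\xi\|^2/2$, and
\[
\|\Phi_j\|^2=\E\ip{t_1}{t_2}^j/j!=O(n^{dj/2}).
\]
Since $\theta\le n^{-d/4-2\eta}$, Proposition~\ref{prop:taylor}(1) with $\psi=1$ shows that $\lambda_it_i+G_i$ has symbol $\Phi(\lambda_i\xi)$, and similarly for $\lambda'_i$. Also $c\,n^{d/2}\le rn^{-4\eta}$. So by Fact~\ref{fact:hermite}(2), $\sqrt{1+c}\,G_0$ has symbol $e^{c\|\xi\|^2/2}$.

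The two tensors in the theorem have the laws of
\[
G_0+\sum_i(\lambda_it_i+G_i)\qquad\text{and}\qquad\sqrt{1+c}\,G_0+\sum_i(\lambda'_it_i+G_i).
\]
Let $\kappa_j$ be the part of degree $2j$ of $\log\Phi$. The products of the symbols are
\[
\exp\Big(p_1(\lambda)\frac{\|\xi\|^2}2+\sum_{j\ge2}p_j(\lambda)\kappa_j\Big)\quad\text{and}\quad\exp\Big(\big(p_1(\lambda')+c\big)\frac{\|\xi\|^2}2+\sum_{j\ge2}p_j(\lambda')\kappa_j\Big).
\]
They agree up to degree $2q=L$, so Lemma~\ref{lem:product} applies.
\end{proof}

\subsection{Analysis for the sampled model}

In this model, adding a spike to Gaussian noise can change the variance of the entries by a detectable amount. We therefore split a noisy spike into two parts. One has independent entries, and the other carries the correlations. Define
\[
\Phi(\xi)=\sum_{S\subseteq\Omega\text{ even}}\ \prod_{\omega\in S}\tanh\xi_\omega .
\]
This series is even and has no quadratic part. Let $\chi,\chi_1,\chi_2,\dots$ be independent uniform vectors in $\{\pm1\}^\Omega$.

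We will use a one-dimensional estimate. Let $f$ be $\varphi$ times a polynomial of bounded degree with bounded coefficients, and let $X$ be a real random variable with $\E|X|^{L+1}=O(\theta^{L+1})$. Taylor's formula with integral remainder gives
\begin{equation}\label{eq:L1}
\Big\|\E f(\cdot-X)-\sum_{j\le L}\frac{\E X^j}{j!}(-\partial)^jf\Big\|_{L^1}=O(\theta^{L+1}).
\end{equation}
By the choice of $L$, we have $n^d\theta^{L+1}\le n^{-C}$.

\begin{lemma}\label{lem:split}
For $0\le\vartheta\le\theta$ there is a random vector $Z$ with symbol $\Phi(\vartheta\xi)$ such that, for every $\Omega$, the total variation distance between $Z+\vartheta\chi$ and $\vartheta t+G$ is $O(n^{-C})$.
\end{lemma}
\begin{proof}
Let $P$ be the Taylor polynomial of degree $L$ of the univariate function $\tanh(\vartheta\xi)$. Let $\delta=n^{-\eta}\theta_*=n^\eta\theta$, and let $h$ be $H_P$ clipped to $[-\delta,\delta]$. The function $h$ is odd. Since $|H_P(y)|=O(\theta(1+|y|)^L)$, clipping occurs only when $|y|\ge n^{\Omega(1)}$. Hence $\|h-H_P\|_{L^2(\varphi)}=n^{-\omega(1)}$. Given a spike $t$, let $Z$ have independent entries with densities $\varphi\cdot(1+t_\omega h)$.

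\emph{The law of $Z+\vartheta\chi$.} Condition on $t$ and fix an entry with $t_\omega=s$. Apply~\eqref{eq:L1} to $f=(1+sP)(-\partial)\varphi$. Up to $O(\theta^{L+1})$ in $L^1$, the density of this entry of $Z+\vartheta\chi$ is $Q(-\partial)\varphi$, where $Q$ is the part of degree at most $L$ of
\[
(1+s\tanh\vartheta\xi)\cosh\vartheta\xi=e^{s\vartheta\xi}.
\]
By~\eqref{eq:L1} again, the same holds for the density of $N(s\vartheta,1)$. Summing over the entries gives the total variation bound.

\emph{The symbol of $Z$.} We generate $Z$ from labels $b\sim\mathbb P_\delta$ by a rejection kernel, as in~\cite{BBH18}. For each $\omega$, draw $g\sim N(0,1)$. Output $g$ with probability $\frac12(1+b_\omega h(g)/\delta)$, and output $-g$ otherwise. Given $b_\omega$, the output has density $\varphi\cdot(1+b_\omega h/\delta)$. Given only $t$, it has density $\varphi\cdot(1+t_\omega h)$, as required.

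Compose a test $A$ with this kernel and apply Proposition~\ref{prop:taylor}(2). This gives
\[
\E A(Z)=\E\Big[A(G)\sum_{\substack{S\subseteq\Omega\text{ even}\\|S|\le L}}\ \prod_{\omega\in S}h(G_\omega)\Big]+O(n^{-C}).
\]
The sum has polynomially many terms, so replacing $h$ by $H_P$ costs $n^{-\omega(1)}$. The sum then equals $H_\Pi(G)$, where $\Pi=\sum_S\prod_{\omega\in S}P(\xi_\omega)$. The polynomial $\Pi$ has bounded degree and agrees with $\Phi(\vartheta\xi)$ up to degree $L$.

Finally, in degree $j\ge1$ only sets with $|S|\le\min(j,L)$ contribute to $\Pi$. Each contributes $O(1)$ monomials, with support exactly $S$ and coefficients $O(\theta^j)$. For good $\Omega$ this gives
\[
\|\Pi_j\|^2=O\big(\theta^{2j}n^\eta\theta_*^{-2j}\big)=O(n^{-2\eta j}).
\]
So the required norm bounds hold, and the terms of degree above $L$ contribute $O(n^{-C})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step} in the sampled model]
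Apply Lemma~\ref{lem:split} to each $\lambda_it_i+G_i$ and each $\lambda'_it_i+G_i$. Up to total variation $O(n^{-C})$, the two tensors become $\sum_iZ_i+W$ and $\sum_iZ'_i+W'$, where
\[
W=G_0+\sum_i\lambda_i\chi_i,\qquad W'=G_0+\sqrt c\,G'+\sum_i\lambda'_i\chi_i .
\]
The entries of $W-G_0$ and $W'-G_0$ are independent and symmetric. By the assumptions on the power sums, they have equal cumulants, and hence equal moments, up to order $L$. By~\eqref{eq:L1}, the total variation distance between $W$ and $W'$ is $O(n^{-C})$.

It remains to compare $\sum_iZ_i$ with $\sum_iZ'_i$. Let $\kappa_j$ be the part of degree $2j$ of $\log\Phi$. Since $\kappa_1=0$, we have
\[
\prod_i\Phi(\lambda_i\xi)=\exp\Big(\sum_{j\ge2}p_j(\lambda)\kappa_j\Big),
\]
and similarly for $\lambda'$. These series agree up to degree $L$, so Lemma~\ref{lem:product} applies.
\end{proof}

\section{Construction of the amplified noise}

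\begin{lemma}\label{lem:move}
For every $q$ there is $c_q\in(0,1]$ with the following property. Let $x\in\prod_{i=0}^{q-1}[16^{-i}/4,\,16^{-i}]$ and $z\in[-c_q,c_q]^q$. Then some $x'\in(0,2]^q$ satisfies
\[
\sum_i(x'_i)^j=\sum_ix_i^j+z_j\qquad\text{for }1\le j\le q.
\]
\end{lemma}
\begin{proof}
The Jacobian determinant of the first $q$ power sums is $q!$ times a Vandermonde determinant. The $q$ intervals are disjoint, so it does not vanish on their product. The claim follows from the inverse function theorem and compactness.
\end{proof}

\begin{theorem}\label{thm:cascade}
Let $\lambda\in(0,1]^m$ be an $M$-ladder of depth $K$ with $M\theta^2\to\infty$, and let $\sigma\ge2^{-K}\sqrt M$. In both models, for every $C>0$ there are a constant $c>0$, coefficients $\lambda'$ and a noise level $\sigma'\ge c\sqrt M$ such that
\[
\sum_{i=1}^m\lambda_it_i+\sigma G\ \approx_C\ \sum_{i=1}^m\lambda'_it_i+\sigma'G .
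\]
\end{theorem}
\begin{proof}
Let $m\le n^a$ and take $q$ from Theorem~\ref{thm:step} for the exponent $C+a$. Put
\[
c^2=\min\big(4^{-2q},\,c_q/(8q)\big),\qquad k_0=K-2q+2 .
\]
If $k_0<0$, then already $\sigma\ge c\sqrt M$, and we change nothing.

Otherwise, define a \emph{group at level $k$} to be a set of $q$ coefficients, one from each of $I_k,I_{k+2},\dots,I_{k+2q-2}$. Each interval is used by at most $q$ levels. So we can choose $\lfloor M/q\rfloor$ groups at each level $0\le k\le k_0$, with all groups disjoint.

The squared coefficients of a group at level $k$, multiplied by $4^k$, form a vector $x$ as in Lemma~\ref{lem:move}. Apply that lemma with $z=(-c_q,0,\dots,0)$. We obtain new coefficients, each at most $\sqrt2\cdot2^{-k}$, for which $p_2,\dots,p_q$ are unchanged and $p_1$ is smaller by $c_q4^{-k}$. A \emph{move} replaces the coefficients of the group by the new ones and adds $c_q4^{-k}$ to the variance of the noise.

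We move all groups, level by level, in the order $k=k_0,k_0-1,\dots,0$. We claim that the variance of the noise is at least $c^24^{-k}M$ when level $k$ begins. For $k=k_0$ this follows from $\sigma^2\ge4^{-K}M$. The moves at level $k$ add
\[
\lfloor M/q\rfloor\,c_q4^{-k}\ \ge\ \frac{c_q}{8q}\,4^{-(k-1)}M
\]
to the variance. This proves the claim for the next level, and also shows that $\sigma'\ge c\sqrt M$ at the end.

During level $k$, the ratio of each old or new coefficient of the group to the noise level is at most $\sqrt2/(c\sqrt M)=o(\theta)$. The spikes outside the group form an independent samplable tensor. So by Theorem~\ref{thm:step}, the tensors before and after each move are related by $\approx_{C+a}$. There are at most $n^a$ moves.
\end{proof}

\section{Collecting pieces together}

We now prove Theorem~\ref{thm:general}, one problem at a time.

\subsection{Tensor decomposition}

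\begin{proof}[Proof of Theorem~\ref{thm:general} for decomposition]
Fix an integer $k\ge1$, a component $i$ and a mode $j_0$. Let $\hat u=u_i^{(j_0)}/\sqrt n$. We show that
\begin{equation}\label{eq:moment}
\E\ip x{\hat u}^{2k}=O(n^{-k/2}).
\end{equation}
This bound is uniform in $i$, since we may take the worst $i$ for each $n$. By Markov's inequality, $|\ip x{\hat u}|>n^{-1/4+\eps}$ then has probability $O(n^{-2k\eps})$. As $k$ is arbitrary, a union bound over $i$ and $j_0$ finishes the proof.

The coefficients other than $\lambda_i$ form an $(M-1)$-ladder. Apply Theorem~\ref{thm:cascade} to them with $C=k$. Use the test that samples the factors of $t_i$, adds $\lambda_it_i$ to its input, runs the algorithm, and outputs $\ip x{\hat u}^{2k}$. Up to an error $O(n^{-k})$ in~\eqref{eq:moment}, we may therefore give the algorithm the input
\[
\lambda_it_i+\sigma'G+W,
\]
where $\sigma'=\Omega(\sqrt M)$ and $W$ is independent and samplable.

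Put $\vartheta=\lambda_i/\sigma'$, so that $\vartheta\le\theta$ for large $n$. Let $A(y)=x^{\otimes2k}$, where $x$ is the output of the algorithm on $\sigma'y+W$. Let $\psi(t_i)=\hat u^{\otimes2k}$, which does not depend on the signs of the factors. Apply Proposition~\ref{prop:taylor}(1) with $C=k$. Since $\|A\|=1$, the Cauchy--Schwarz inequality and Fact~\ref{fact:hermite}(1) bound the $j$-th term of the expansion by
\[
\frac{\vartheta^j}{j!}\Big(\E_G\big\|\E_t\,\psi(t)H_{\ip t\xi^j}(G)\big\|^2\Big)^{1/2}
=\frac{\vartheta^j}{\sqrt{j!}}\Big(\E\ip{\hat u}{\hat u'}^{2k}\ip t{t'}^j\Big)^{1/2},
\]
where primes denote an independent copy. We have $\E\ip{\hat u}{\hat u'}^{4k}=O(n^{-2k})$. So by the Cauchy--Schwarz inequality and Lemma~\ref{lem:overlap}, this term is $O\big(n^{-k/2}(\vartheta n^{d/4})^j\big)=O(n^{-k/2})$. There are $O(1)$ terms, which proves~\eqref{eq:moment}.
\end{proof}

\subsection{Tensor completion}

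\begin{proof}[Proof of Theorem~\ref{thm:general} for completion]
Let $\alpha$ be the conditional probability in Theorem~\ref{thm:compl}. Consider the following test on input $(\Omega,y)$. Draw a uniform index $\omega$ and reject if $\omega\notin\Omega$. Otherwise delete $\omega$ from the input, run the algorithm, and accept if $|\widehat\T_\omega-y_\omega|\le2\kappa\sqrt M$.

Given $\omega\in\Omega$, the set $\Omega\setminus\{\omega\}$ has the law of $\Omega$ conditioned on $\omega\notin\Omega$. The noise in $\wt\T$ has standard deviation $o(\sqrt M)$. Hence the test accepts $\wt\T$ with probability at least $p(\alpha-o(1))$.

Now run the test on the tensor given by Theorem~\ref{thm:cascade} with $C=d$. The entry $y_\omega$ contains a Gaussian of standard deviation at least $c\sqrt M$ that is independent of $\widehat\T$. So the test accepts with probability at most $2p\kappa/c$. The two probabilities differ by $O(n^{-d})=o(p)$. Therefore $\alpha\le2\kappa/c+o(1)$.
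\end{proof}

\subsection{Relaxations of the nuclear norm}

The idea is to add a mask of small nuclear norm, and then to absorb the $m$ spikes into the coefficients of the mask.

\begin{proof}[Proof of Theorem~\ref{thm:general} for norms]
The function $\val$ is a seminorm on $\R^\Omega$ and is at most $1$ on every spike. In the full model, each standard basis tensor $\mathbf e_\omega$ is $n^{-d/2}$ times a spike. In the sampled model, $\mathbf e_\omega=\E[t_\omega t]$. In both cases it follows that $\val(y)\le\|y\|_1$.

Let $S=\sum_{i\le m}t_i$ and $M=\lceil n^\eps\theta_*^{-2}\rceil$, and fix $C>0$. It suffices to show that $\val(S)=O(\sqrt{mM})$ with probability $1-O(n^{-C})$. If $m\le M$, this is the triangle inequality. So let $M<m\le n^a$, and take $q$ from Theorem~\ref{thm:step} for the exponent $C+a$.

\emph{The mask.} Choose $K=O(\log n)$ so that $\sigma=2^{-K}\sqrt M\le n^{-d-1}$. Let $X$ be the sum of $\sigma G$ and of $M$ fresh spikes with coefficient $2^{-k}$ for each $0\le k\le K$. Then w.h.p.\ $\val(X)\le2M+1$. By Theorem~\ref{thm:cascade}, $X\approx_CX'$, where $X'$ contains Gaussian noise of level $\Omega(\sqrt M)$.

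Let $Y$ be the sum of $M$ further groups of $q$ fresh spikes. In each group the squared coefficients are $x^{(0)}=(1,16^{-1},\dots,16^{-(q-1)})$. Then $\val(Y)\le qM$.

\emph{Absorbing the spikes.} Put $b=\lceil m/M\rceil$ and $\mu=\sqrt{c_q/b}\le1$. For $1\le s\le b$, Lemma~\ref{lem:move} with $z_j=s\mu^{2j}$ gives a vector $x^{(s)}\in(0,2]^q$. For $0\le s<b$, the vectors $(x^{(s)},\mu^2)$ and $(x^{(s+1)},0)$ have the same first $q$ power sums.

Assign at most $b$ spikes of $\mu S$ to each group. We delete these spikes one at a time, and each time we change the squared coefficients of the group from $x^{(s)}$ to $x^{(s+1)}$. In the presence of the noise in $X'$, each deletion is covered by Theorem~\ref{thm:step} with $r=q+1$ and an unchanged noise level. Let $Y'$ be the sum of the groups at the end. It consists of $qM$ spikes with coefficients at most $\sqrt2$, and
\[
X+Y+\mu S\ \approx_C\ X'+Y+\mu S\ \approx_C\ X'+Y'\ \approx_C\ X+Y' .
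\]

\emph{Conclusion.} W.h.p.\ $\val(X+Y')\le2M+1+\sqrt2\,qM$. Comparing the computed value of $\val$ with a threshold is a test. Hence $\val(X+Y+\mu S)=O(M)$ with probability $1-O(n^{-C})$. The triangle inequality now gives $\mu\val(S)=O(M)$. Since $1/\mu=O(\sqrt{m/M})$, we get $\val(S)=O(\sqrt{mM})$.
\end{proof}

\appendix
\section{The obstructions are computational}\label{app}

We justify the comparisons with exhaustive search made in the introduction. The main theorems do not depend on this appendix.

\paragraph{Decomposition and nuclear norm.}
Consider the full model with $d=3$, $n\le m\le n^2/\log^3n$ and $\lambda\in(0,1]^m$. Let $\hat u_i,\hat v_i,\hat w_i$ be the factors scaled to unit length. We claim that, with probability $1-o(1)$, all unit vectors $x,y,z$ satisfy
\begin{equation}\label{eq:inj}
\Big|\sum_i\lambda_i\ip{\hat u_i}x\ip{\hat v_i}y\ip{\hat w_i}z\Big|\le O(\log n)\max_i|\ip{\hat u_i}x|+o(1).
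\end{equation}
Condition on the $\hat u_i$. With probability $1-o(1)$ they form a matrix of norm $O(\sqrt{m/n})$. Fix $x,y,z$ and let $a_i=\lambda_i\ip{\hat u_i}x$. The variables $\ip{\hat v_i}y\ip{\hat w_i}z$ are independent and centered, with subexponential norm $O(1/n)$. By Bernstein's inequality, the sum is $O\big((\|a\|_2\sqrt s+\|a\|_\infty s)/n\big)$ except with probability $2e^{-s}$. Take $s$ to be a large multiple of $n\log n$. A union bound over an $n^{-5}$-net proves~\eqref{eq:inj}.

For a ladder, the trilinear form of $n^{-3/2}\T$ has value at least $1/2-o(1)$ at the largest component, with probability $1-o(1)$. The noise in $n^{-3/2}\wt\T$ has injective norm $O(\sqrt M/n)=o(1)$. So by~\eqref{eq:inj}, a maximizer of the trilinear form of $\wt\T$ has correlation $\Omega(1/\log n)$ with some $\hat u_i$.

For equal coefficients, $\sum_i\hat u_i\otimes\hat v_i\otimes\hat w_i$ has squared Frobenius norm $(1+o(1))m$ with probability $1-o(1)$. By~\eqref{eq:inj}, its injective norm is $O(\log n)$. By duality, its nuclear norm is $\Omega(m/\log n)$.

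\paragraph{Completion.}
Consider the geometric ladder in the sampled model with $K\ge\log n$, and fix $\kappa>0$. W.h.p.\ all entries of $\T$ are at most $\sqrt M\log n$ in absolute value, and all noise entries are at most $\kappa\sqrt M/5$. Search the $2^{dmn}$ choices of sign factors for a tensor that obeys the first bound and fits the observations within $\kappa\sqrt M/5$.

A candidate at mean squared distance at least $\kappa^2M$ from $\T$ differs from $\T$ by at least $\kappa\sqrt M/2$ on a fraction $\Omega(1/\log^2n)$ of the entries. It is rejected if any of these entries is observed, so it survives with probability $e^{-\Omega(N/\log^2n)}$. By a union bound, $N\ge mn\log^3n$ entries suffice for mean squared error $\kappa^2M$.

\end{document}
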